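# The Kolmogorov–Johnson–Mehl–Avrami law for a supersaturated lattice gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Glauber dynamics of a lattice gas with Kac interaction, in infinite volume, in any dimension and at any activity between saturation and the spinodal. We prove that, in the Kac limit, the vapour condenses according to the Kolmogorov–Johnson–Mehl–Avrami theory. Nuclei form a Poisson process in space-time and grow as balls of constant speed, and the fraction of vapour decays as $\exp(-\mathrm{const}\cdot t^{d+1})$. The intensity of the Poisson process is the exit rate, per unit volume, of a quasi-stationary distribution. Its exponential order is the mountain-pass value of the van der Waals free energy. Except for this last identification, detailed balance is not used.

**Keywords**: Quasi-stationary distribution; Metastability; Nucleation and growth; Avrami law; Kac potential

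**AMS MSC 2020**: 82C26; 60K35; 82C22.

## 1 Introduction

A vapour exchanging particles with a reservoir can be modelled by letting each site of the lattice $\gamma\mathbb Z^d$ undergo the reactions
$$\text{empty}\ \underset{1-F(v)}{\overset{F(v)}{\rightleftharpoons}}\ \text{occupied},\tag{1.1}$$
where $v$ is the density of particles within distance one of the site and $F$ is increasing. For small $\gamma$ and suitable $F$, there is a metastable vapour of density $\rho_-$ and a stable liquid of density $\rho_+$. We ask how the first turns into the second.

According to Becker and Döring [3], liquid nuclei appear at a constant and very small rate $J$ per unit volume. Penrose [23] constructed metastable solutions of their cluster equations. Hingant and Yvinec [17] showed that, in the stochastic Becker–Döring model, the nucleation rate is the exit rate of an explicit quasi-stationary distribution (QSD), which is reached long before nucleation. In that model clusters are independent and have no position, and the description stops at the first nucleus.

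The classical account of the whole transition is due to Kolmogorov [19], Johnson and Mehl [18] and Avrami [1] (KJMA). It postulates that nuclei form a homogeneous Poisson process in space-time, that each grows at a constant speed, and that the liquid occupies the union of the resulting balls.

We know of no derivation of these postulates from a reversible particle dynamics. For the nearest-neighbour Ising model in infinite volume, the logarithm of the relaxation time was found by Schonmann and Shlosman [25], Dehghanpour and Schonmann [12], and Cerf and Manzo [8]. Finer results concern the first droplet in a finite volume [6, 15], or irreversible growth rules in which nuclei are supplied by hand [4, 16]. For Kac interactions, Penrose and Lebowitz [24] bounded the escape rate from the vapour, the mean-field equation was derived in [11], and Comets [10] studied nucleation on a fixed torus by large deviations. See [2, 7] for recent results on transition times in related mean-field and infinite-dimensional systems.

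In this paper we prove the KJMA theory for (1.1) as $\gamma\to0$ (Theorem 8.1). In particular, starting from the empty lattice,
$$\mathbf P\big\{\text{the origin is occupied at time } tJ_\gamma^{-1/(d+1)}\big\}\longrightarrow \rho_+-(\rho_+-\rho_-)\exp\Big(-\frac{\omega_dc_*^d}{d+1}\,t^{d+1}\Big),\tag{1.2}$$
where $c_*$ is the speed of the mean-field front and $\omega_d$ is the volume of the unit ball. As in [17], $J_\gamma$ is the exit rate of a QSD, here per unit volume (Theorem 6.1). In the reversible case $\gamma^d\log J_\gamma\to-\Gamma$, where $\Gamma$ is the free energy barrier (Theorem 7.1). We do not compute the prefactor of $J_\gamma$, and we do not treat nearest-neighbour interactions.

The main obstacle is that the time scale in (1.2) is exponentially shorter than $1/J_\gamma$. A long-lived intermediate droplet could make the nucleation rate vary on this scale, and so change the exponent $d+1$. We exclude this without classifying critical droplets, by showing that every eternal solution of the mean-field equation, other than the vapour, can be pushed into the liquid phase at an arbitrarily small cost. The use of translates to detect instability goes back to the stationary theory of reaction-diffusion equations [22]; see also [21]. The coupling with the process started from the empty state follows [17].

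**Outline**: The process is constructed in Sec. 2. Sec. 3 collects facts on the mean-field equation and on the law of large numbers. The instability theorem is proved in Sec. 4, and Sec. 5 deduces that the process quickly either nucleates or forgets its past. The rate $J_\gamma$ and the QSD are studied in Sec. 6, and the barrier in Sec. 7. These results are combined in Sec. 8 to give the KJMA law.

**Notation**: We take $d\ge1$ and $1/\gamma\in\mathbb N$, and set $n=\gamma^{-d}$. All statements about the particle system are for $\gamma$ small. $B(x,R)$ is the closed Euclidean ball, $|\cdot|$ also denotes Lebesgue measure, and $\|\mu-\nu\|$ is the total variation distance. Constants $C,c,c_0,c_1,\dots$ are positive and independent of $\gamma$.

## 2 The model

The *field* of a configuration $\eta\in\{0,1\}^{\gamma\mathbb Z^d}$ is
$$v^\eta(x)=\gamma^d\sum_yK(x-y)\eta(y),\qquad x\in\mathbb R^d.$$
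We assume throughout:

* **(H1)** $K\ge0$ is $C^2$, radial, nonincreasing in $|x|$, supported in $B(0,1)$, and $\int K=1$.
* **(H2)** $F:\mathbb R\to(0,1)$ is smooth, with $F'$ positive and bounded. It has exactly three fixed points $\rho_-<\rho_0<\rho_+$, and $F'(\rho_\pm)<1<F'(\rho_0)$.
* **(H3)** $\int_{\rho_-}^{\rho_+}(F(v)-v)\,dv>0$.

Each site $y$ carries an independent Poisson process of *marks* $(t,U)\in\mathbb R\times[0,1]$ of unit intensity. At a mark we set
$$\eta_t(y)=\mathbf 1\Big\{U\le F\Big(\gamma^d\sum_{y'\ne y}K(y-y')\eta_{t-}(y')\Big)\Big\}.$$
All processes use the same marks, so the order between configurations is preserved. We write $v_t=v^{\eta_t}$, and $\eta^{[s]}$ for the process started from the empty configuration at time $s$.

The main example is the *Kac gas*,
$$F(v)=\frac{ze^{\beta v}}{1+ze^{\beta v}},\qquad \beta>4,\quad z_s=e^{-\beta/2}<z<z_{sp},$$
where $z_{sp}$ is the spinodal activity, at which $\rho_-$ and $\rho_0$ merge. On a torus, or in a box with empty exterior, it is reversible for
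$$\mu(\eta)\propto z^{\sum\eta(y)}\exp\Big(\frac{\beta\gamma^d}2\sum_{y\ne y'}K(y-y')\eta(y)\eta(y')\Big).\tag{2.1}$$

Influence travels along *chains*, that is, time-ordered sequences of marks whose consecutive sites are within distance one. In a time interval of length $t$, the expected number of chains of $k$ marks ending at a given site is at most $(Cnt)^k/k!$. Hence the process is well defined, and for $t\ge1$,
$$\mathbf P\{\text{a chain in }[-t,t]\text{ ending at a given site covers a distance }n^2t/4\}\le e^{-t}.\tag{2.2}$$

We also use the process on the torus $\mathbb T_\ell=(\mathbb R/\ell\mathbb Z)^d$, for integers $\ell\ge n$. The estimates of Secs. 3 and 5 hold there with the same proofs.

## 3 Behaviour of one droplet

The mean-field equation is
$$\partial_tv=-v+K*F(v).\tag{3.1}$$
It is an ordinary differential equation in the space of bounded functions, and $S_t$ denotes its flow. With $A=e\sup F'$, Gronwall's lemma in a weighted supremum norm gives
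$$(S_tv-S_tw)(x)\le e^{At}\sup_y e^{-|x-y|}(v-w)_+(y).\tag{3.2}$$
This expresses both locality and the comparison principle, and it extends to sub- and supersolutions. Spatially constant solutions obey $\dot v=F(v)-v$.

Let $\mathcal V$ be the set of $v:\mathbb R^d\to[0,2]$ such that $v$ and $\nabla v$ are $C_1$-Lipschitz. For $C_1$ large, $\mathcal V$ contains all fields $v^\eta$ and is preserved by $S_t$, $t\ge 0$. It is compact for local $C^1$ convergence. We fix $\delta_0,\kappa>0$ such that $F'\le1-\kappa$ within distance $3\delta_0$ of $\rho_\pm$.

Let $K_1$ be the one-dimensional marginal of $K$. By [13] (see also [9]), there are $c_*>0$ and a profile $\phi$ with $\phi'<0$ and $\phi(\mp\infty)=\rho_\pm$ such that
$$-c_*\phi'=-\phi+K_1*F(\phi).$$
The sign of $c_*$ is that of the integral in (H3). The next lemma uses the method of [14].

**Lemma 3.1.** *Let $\theta\in(\rho_0,\rho_+)$ and let $R_0$ be large enough. For every $\delta\in(0,c_*)$, as $t\to\infty$,*

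1. $\inf\{S_tv(x):\ v\ge\theta\mathbf 1_{B(0,R_0)},\ |x|\le(c_*-\delta)t\}\to\rho_+$;
2. $\sup\{S_tv(0):\ v\le2,\ v\le\rho_-+\delta_0\text{ on }B(0,(c_*+\delta)t)\}\to\rho_-$.

*Proof.* Put $w^-=\phi(|x|-r(t))-q$ with $\dot r=c_*-\delta/2$, and $w^+=\phi(r(t)-|x|)+q$ with $\dot r=-c_*-\delta/2$. Writing $\xi$ for the argument of $\phi$, we have, uniformly as $r\to\infty$,
$$\partial_tw^\pm+w^\pm-K*F(w^\pm)=\pm\big(\tfrac\delta2|\phi'(\xi)|+q\big)-K_1*[F(\phi\pm q)-F(\phi)](\xi)+o(1).$$
For $q\le\delta_0$ and $\xi$ outside a fixed compact interval, the convolution has modulus at most $(1-\kappa)q$. Inside this interval it is at most $\frac\delta2|\phi'|$ if $q$ is small. So for $q$ small and $r\ge r(q,\delta)$, $w^-$ is a subsolution and $w^+$ is a supersolution.

Suppose $v\geq0$, and $v\ge\theta$ on a ball whose radius is large in terms of $q,\delta$. By (3.2) and comparison with constant solutions, after a fixed time the solution is at least $\rho_--q/2$ everywhere and at least $\rho_+-q$ on a large ball. It then lies above $w^-$. One choice of $q,\delta$ determines $R_0$ and shows that the solution eventually exceeds $\theta$ on arbitrarily large balls. The argument then applies to all small $q,\delta$, which proves 1.

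In case 2, after a fixed time the solution is at most $\rho_++q/2$ everywhere and at most $\rho_-+q$ on $B(0,(c_*+\delta)t-C)$. It then lies below $w^+$ with initial radius $(c_*+\delta)t-C'$. At time $t$ the radius still exceeds $\delta t/2-C'$, so the upper limit is at most $\rho_-+q$. ∎

We fix such $\theta$ and $R_0$, and put $\theta'=(\theta+\rho_+)/2$. A point $(x,t)$ is

* a *seed* if $v_t\ge\theta$ on $B(x,R_0)$;
* *calm* if $|v_t(x)-\rho_-|\le\delta_0$;
* *high* if $v_t(x)>\rho_-+\delta_0$.

The following is a local form of the law of large numbers of [10, 11].

**Lemma 3.2.** *Given $T,a>0$, there are $R,c_1>0$ such that, for every $x$ and every initial configuration,*
$$|v_t-S_tv_0|\le a\quad\text{on }B(x,1/a)\times[0,T]$$
*on an event of probability at least $1-e^{-c_1n}$ which depends only on the marks in $B(x,R)\times[0,T]$.*

*Proof.* The process lies between the two processes frozen to $0$ and to $1$ outside $B(x,R)$. For each of them, and $y\in B(x,R-1)$,
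$$v_t(y)=v_0(y)+\int_0^t(-v_s+K*F(v_s))(y)\,ds+M_t(y)+O(\gamma T),$$
where the martingale $M_t(y)$ has jumps $O(1/n)$ at rate $O(n)$. For any $a'>0$, the exponential martingale inequality gives $\sup_{t\le T}|M_t(y)|\le a'$ outside probability $e^{-cn}$. The other terms are uniformly Lipschitz in $y$ up to $O(\gamma)$, so a finite net makes this bound uniform in $y$. Gronwall's lemma, with the weight of (3.2), bounds the error on $B(x,1/a)$ by $C(T)(a'+\gamma+e^{1/a-R})$. ∎

**Lemma 3.3.** *There are $c_0,R_1,T_0$ such that, for $R,t\le e^{c_0n}$, each of the following holds with probability at least $1-e^{-c_0n}$.*

1. *If $B(x,R+R_1(t+1))$ is calm at time $0$, then $B(x,R)$ is calm at all integer times in $[0,t]$, and $|v_s-\rho_-|\le2\delta_0$ there for all $s\le t$.*
2. *For $\eta^{[0]}$, the same conclusions hold on $[T_0,t]$, and $v_s\le\rho_-+2\delta_0$ on $B(x,R)$ for $s\le T_0$.*

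*Proof.* In unit time, constant solutions contract $[\rho_--\delta_0,\rho_-+\delta_0]$ by a factor $e^{-\kappa}$. By (3.2) and Lemma 3.2, a unit cube whose $R_1$-neighbourhood is calm is again calm one unit of time later, and satisfies the $2\delta_0$ bound in between, outside probability $e^{-cn}$. A union bound gives 1 for $c_0$ small. For 2, use Lemma 3.2 and $S_t0\uparrow\rho_-$ first. ∎

Applying Lemma 3.2 once more, over a long fixed time, we obtain for $n\le t\le e^{c_0n}$ and any fixed $M$,
$$\sup_{B(x,M)\times[t-M,t]}\big|v^{\eta^{[0]}}-\rho_-\big|\to0\quad\text{in probability}.\tag{3.3}$$

## 4 Long-time behaviour of the mean-field equation

Let $\varepsilon>0$ and $R\ge1$. We say that $v$ is *$(\varepsilon,R)$-ignitable at $x$* if, for some $t\le R$,
$$\inf_{B(x,R_0)}S_t\big(v+\varepsilon R^{-d-1}\mathbf 1_{B(x,R)}\big)>\theta'.$$
By (3.2), this is an open condition on $v\in\mathcal V$ for locally uniform convergence.

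**Theorem 4.1.** *For every $\varepsilon>0$ there is an integer $T$ with the following property. Let $v\in\mathcal V$ and $|S_Tv(y)-\rho_-|>\delta_0/2$. Then there are $s\le2T$, $R\le T$ and $x\in B(y,T)$ such that $S_sv$ is $(\varepsilon,R)$-ignitable at $x$ and $S_sv\le(1+\rho_+)/2$ everywhere.*

An *eternal solution* is a solution $u:\mathbb R\to\mathcal V$ of (3.1). Comparison with constant solutions gives $\rho_-\le u\le\rho_+$. The *hull* of $u$ is the closure of its space-time translates, a compact set of eternal solutions.

**Lemma 4.2.** *Let $u\not\equiv\rho_-$ be an eternal solution. There are $\bar u$ in its hull, $C,\chi>0$ and $\theta''>\theta'$ such that, for all large integers $k$,*
$$S_k\big(\bar u(-k)+Ce^{-\chi k}\big)\ge\theta''\quad\text{on }B(0,R_0).$$

*Proof.* Suppose the hull contains a solution which, at some time, is a constant larger than $\rho_-$. By uniqueness it is spatially constant at all times. Its limit as $t\to-\infty$ is $\rho_0$ or $\rho_+$, and belongs to the hull. Both constants satisfy the conclusion, since $F'(\rho_0)>1$. From now on we assume that
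$$\text{no element of the hull is, at any time, a constant larger than }\rho_-.\tag{4.1}$$

*Step 1: $M:=\sup u>\rho_0$.* Some $\bar u$ in the hull attains the value $M$ at time $0$. If $M\le\rho_0$, then at any point where it does,
$$0=\partial_t\bar u=K*F(\bar u)-M\le F(M)-M\le0.$$
So the closed set $\{\bar u(\cdot,0)=M\}$ is also open, contradicting (4.1).

After a translation, we thus have $u(0,0)\ge\rho_0+2a$ for some $a>0$. Let $r_*$ be a radius given by Lemma 3.1 for the level $\rho_0+a$. Define the dilation
$$D_rv(x)=\sup_{|e|\le1}v(x+re).$$
Comparison with each translate of $u$ gives
$$S_1D_ru(t-1)\ge D_ru(t).\tag{4.2}$$
We shall show that (4.2) has enough slack to let $r$ grow exponentially.

*Step 2: contraction in the vapour.* There are $R_2$ and $\alpha<1$ with the following property. If $\rho_-\le w\le\rho_+$, and $w\le\rho_-+\delta_0$ on $B(x,R_2)$, then
$$S_1(w-b)(x)\ge S_1w(x)-\alpha b,\qquad0<b\le\delta_0.\tag{4.3}$$
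Indeed, for $R_2$ large, (3.2) keeps both solutions within $2\delta_0$ of $\rho_-$ on $B(x,R_2/2)\times[0,1]$. Their difference divided by $b$ solves $\partial_sh=-h+K*(fh)$ with $h(0)=1$. Here $0\le f\le\sup F'$, and $f\le1-\kappa$ on that ball. The weighted Gronwall estimate gives $h(x,1)\le e^{-\kappa}+Ce^{-R_2/2}$, which proves (4.3).

*Step 3: strict gain elsewhere.* Call $(x,t)$ *active* if $u(\cdot,t-1)>\rho_-+\delta_0$ somewhere in $B(x,R_2+r_*)$. We claim that there is $g_0>0$ such that, at all active points,
$$\big(S_1D_ru(t-1)-D_ru(t)\big)(x)\ge g_0r,\qquad0<r\le r_*.\tag{4.4}$$

If not, there are translates $u_j\to\bar u$, active at $(0,0)$, and radii $r_j\to r\in[0,r_*]$ for which the left side at $(0,0)$ is $o(r_j)$. Choose $e_j$ in the unit ball with $D_{r_j}u_j(0,0)=u_j(r_je_j,0)$. We may assume $e_j\to\bar e$. The function
$$h_j(s)=r_j^{-1}\big[S_sD_{r_j}u_j(-1)-u_j(\cdot+r_je_j,s-1)\big]$$
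is nonnegative and satisfies $\partial_sh_j\ge-h_j+f_0K*h_j$, where $f_0=\min_{[0,2]}F'>0$. The kernel $P=\exp(-1)\sum_{m\ge1}f_0^mK^{*m}/m!$ is positive everywhere, and for each $|e|\le1$,
$$o(1)=h_j(0,1)\ge\int P(y)\,\frac{[u_j(y+r_je,-1)-u_j(y+r_je_j,-1)]_+}{r_j}\,dy.$$

Put $\psi=\bar u(\cdot,-1)$. If $r>0$, Fatou's lemma gives $D_r\psi\le\psi(\cdot+r\bar e)$. If $r=0$, it gives $\nabla\psi\cdot(\bar e-e)\ge0$ for all $|e|\le1$, which integrates to the same inequality with $r$ replaced by $1$. In both cases, iteration yields $\psi(\cdot+mr\bar e)\ge D_{mr}\psi$ for some $r>0$ and all $m\geq1$.

These translates of $\psi$ therefore converge to the constant $\sup\psi$. Since $u_j$ was active at $(0,0)$, this constant is at least $\rho_-+\delta_0$. This contradicts (4.1) and proves (4.4).

*Step 4: iteration.* Choose $\sigma>0$ with $e^A\sigma\le g_0$ and $\sigma r_*\le\min(a,\delta_0,\rho_-)$. At active points use (3.2) and (4.4), and at the other points use (4.3) and (4.2). We obtain everywhere
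$$S_1\big(D_ru(t-1)-\sigma r\big)\ge D_ru(t)-\alpha\sigma r,\qquad0<r\le r_*.$$
Let $e^\chi=1+(1-\alpha)\sigma/C_1$ and $r'=e^\chi r$. As $u$ is $C_1$-Lipschitz, the right side is at least $D_{r'}u(t)-\sigma r'$. Starting from $r=r_*e^{-\chi k}$ and using $u+C_1r\ge D_ru$, we get
$$S_k\big(u(-k)+C_1r_*e^{-\chi k}\big)\ge D_{r_*}u(0)-\sigma r_*\ge(\rho_0+a)\mathbf 1_{B(0,r_*)}.$$
By Lemma 3.1, after a further integer time independent of $k$, the solution exceeds some $\theta''>\theta'$ on $B(0,R_0)$. A time translate of $u$ is the required $\bar u$. ∎

*Proof of Theorem 4.1.* Suppose that for every $T$ there is a counterexample $v_T$, with $y=0$. Along a subsequence, $t\mapsto S_{T+t}v_T$ converges to an eternal solution $u\not\equiv\rho_-$. Take $\bar u$ from Lemma 4.2 and $R=(A+1)k$.

By (3.2), restricting the perturbation $Ce^{-\chi k}$ to $B(0,R)$ changes the solution at time $k$ by $O(e^{-k})$ on $B(0,R_0)$. Also $Ce^{-\chi k}\le\varepsilon R^{-d-1}$ for large $k$. So $\bar u(-k)$ is $(\varepsilon,R)$-ignitable at $0$ for some $k$.

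By openness, $u(t)$ is $(\varepsilon,R)$-ignitable at $x$ for some $(x,t)$, and so is $S_{T+t}v_T$ for large $T$ in the subsequence. Finally, $S_{T+t}v_T\le S_{T+t}2\to\rho_+$. This is a contradiction. ∎

## 5 Loss of memory

We now show that, within a subexponential time, the process either produces a seed or merges with the process started from the empty state.

**Theorem 5.1.** *Let $a_0=c_0/(4d)$. There are integers $L=L_\gamma\ge n^5$ with $\log L=o(n)$ such that the following holds. For every initial configuration and every ball $B=B(x,R)$ with $R\le e^{a_0n}$, with probability at least $1-e^{-n^2}$, one of these events occurs:*

* **(a)** *there is a seed in $B(x,R+n^2L)\times[0,L/2]$;*
* **(b)** *$\eta_t=\eta^{[0]}_t$ on $B$ for all $t\in[L/2,L]$, and $B$ is calm at $n$ consecutive integer times in $[0,L/2]$.*

We first check that the noise can supply the perturbation of Theorem 4.1.

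**Lemma 5.2.** *Let $\varepsilon$ be small and $T$ as in Theorem 4.1. If $|S_Tv_0(y)-\rho_-|>\delta_0/2$, there is a seed in $B(y,T)\times[0,3T+1]$ with probability at least $e^{-C\varepsilon n}$, where $C$ does not depend on $\varepsilon$.*

*Proof.* Take $s,R,x$ from Theorem 4.1. Put $r=\varepsilon R^{-d-1}$ and $a=ce^{-AR}$, with $c$ a small constant independent of $\varepsilon$. By Lemma 3.2, with probability tending to one, $|v_s-S_sv_0|\le a$ on a ball $B'$ around $x$ of arbitrarily large fixed radius. We condition on such an $\eta_s$.

The empty sites then have field at least $(1-\rho_+)/4$ on $B(x,R)$. By random thinning, there is a set $Z$ of at most $CrR^dn$ empty sites whose field is at least $r$ on $B(x,R)$. Require each site of $Z$ to have exactly one mark in $(s,s+a]$, with $U\le F(0)$. This has probability
$$(ae^{-a}F(0))^{\#Z}\ge e^{-CrR^{d+1}n}=e^{-C\varepsilon n}.$$

Independently, with probability tending to one, the marks at the other sites change the field on $B'$ by at most $Ca$. Thus $v_{s+a}\ge S_sv_0+r\mathbf 1_{B(x,R)}-Ca$ on $B'$. By ignitability and (3.2), $S_tv_{s+a}\ge(\theta+\theta')/2$ on $B(x,R_0)$ for some $t\le R$, provided $c$ is small and $B'$ is large. Lemma 3.2 concludes the proof. ∎

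**Lemma 5.3.** *Fix $\varepsilon>0$. For every initial configuration and $R\le2e^{a_0n}$, with probability at least $e^{-\varepsilon n}$, one of these events occurs:*

* *there is a seed in $B(x,R+n^4)\times[0,n^2]$;*
* *$\eta_{n^2}=\eta^{[0]}_{n^2}$ on $B(x,R)$, and this ball is calm at all integer times in $[n^2/2,n^2]$.*

*Proof.* Choose $T$ so that the bound of Lemma 5.2 is at least $e^{-\varepsilon n/2}$. Let $B_k=B(x,R+n^4-(k+2)M)$, with $M$ a constant large in terms of $T$. Let $\zeta$ be the first $k\geq0$ such that $|S_Tv_{kT}-\rho_-|>\delta_0/2$ somewhere in $B_{-1}$.

If $\mathbf P\{\zeta<n\}\ge1/2$, the result follows from Lemma 5.2 and the Markov property. It is therefore enough to show that the second event holds on $\{\zeta\ge n\}$, up to probability $o(1)$.

Let $N_k$ count the unit lattice cubes that meet $B_k$ and are not entirely calm at time $kT$. On $\{\zeta>k\}$, Lemma 3.2 shows that each cube is counted in $N_{k+1}$ with conditional probability at most $e^{-c_1n}$. For all but $CN_k$ of these cubes, Lemma 3.3 gives the bound $e^{-c_0n}$. There are at most $e^{c_0n/2}$ cubes, so
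$$\mathbf E[N_{k+1};\zeta\ge k+1]\le Ce^{-c_1n}\,\mathbf E[N_k;\zeta\ge k]+e^{-c_0n/2}.$$
Hence $\mathbf P\{\zeta\ge n,N_n>0\}\to0$.

Let $\zeta'$ be the first time $t\ge nT$ at which the field of $\eta$ or of $\eta^{[0]}$ is farther than $2\delta_0$ from $\rho_-$ somewhere in $B(x,R+n^4/2)$. By Lemma 3.3, on $\{N_n=0\}$ and up to probability $o(1)$, the calmness assertion holds and $\zeta'>n^2$. For sites $y$ in this ball and $t\ge nT$, the function $q_t(y)=\mathbf P\{\eta_t(y)\ne\eta_t^{[0]}(y),\ \zeta'>t\}$ satisfies
$$\partial_tq_t(y)\le-q_t(y)+(1-\kappa)\gamma^d\sum_{y'}K(y-y')q_t(y').$$
By comparison,
$$q_t(y)\le e^{-\kappa(t-nT)/2}+e^{-\kappa(R+n^4/2-|y-x|)/2}.$$
At $t=n^2$, the sum over the sites of $B(x,R)$ tends to zero. ∎

*Proof of Theorem 5.1.* By a diagonal argument, Lemma 5.3 holds with $\varepsilon=\varepsilon_\gamma\to0$. Put $L=n^5\lceil e^{\varepsilon_\gamma n}\rceil$. Apply the lemma with radius $R'=R+n^2L/2$ on successive intervals of length $n^2$ in $[0,L/2]$. All these attempts fail with probability at most $e^{-n^3/3}$.

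A success of the first kind gives (a). Consider a success of the second kind on $[s,s+n^2]$. Since $\eta^{[s]}\le\eta^{[0]}\le\eta$, we have $\eta=\eta^{[0]}$ on $B(x,R')$ at time $s+n^2$. By (2.2), this equality persists on $B$ until time $L$, outside probability $e^{Cn-L}$. ∎

## 6 A quasi-stationary distribution

Start a process from the empty state at time $t-L$, using only the marks in $B(x,n^2L)$. If $(x,t)$ is a seed of this process, we call it a *germ*. The set $\mathcal G$ of germs is invariant in law under integer translations. Its restrictions to sets at supremum distance at least $\Delta=3n^2L$ are independent. By monotonicity, a germ at a time $t\ge L$ is a seed of every process started at time $0$.

Let $Q\subset\mathbb R^{d+1}$ be a cube of side $n\Delta$ with integer corners. We define the *nucleation rate* and the associated scale by
$$J_\gamma=\frac{p}{|Q|},\qquad p=\mathbf P\{\mathcal G\cap Q\ne\emptyset\},\qquad\tau=J_\gamma^{-1/(d+1)}.$$
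Lemma 3.3 gives $p\le e^{-c_0n}$. Forcing all sites of a ball of radius $R_0+1$ to become occupied within one unit of time gives $p\ge e^{-Cn}$. Hence
$$e^{-Cn}\le J_\gamma\le e^{-c_0n}.\tag{6.1}$$

On $\mathbb T_\ell$, let $\mathcal T$ be the time of the first seed. The configurations without seeds form a finite decreasing set, so the killed chain is irreducible. It has a unique QSD $\Pi^{qsd}$, with exit rate $\lambda=-\lim_t t^{-1}\log\mathbf P_\emptyset\{\mathcal T>t\}$.

**Theorem 6.1.** *Let $a>0$ and $e^{an}\le\ell\le e^{a_0n/2}$. As $\gamma\to0$,*
$$\lambda=(1+o(1))\,J_\gamma\ell^d,$$
*and $\lambda\mathcal T$ converges under $\mathbf P_\emptyset$ to an exponential variable of mean one. Moreover,*
$$\sup_{t\ge L}\big\|\mathbf P_\emptyset\{\eta_t\in\cdot\mid\mathcal T>t\}-\Pi^{qsd}\big\|\le e^{-cn}.$$

Thus the QSD is reached in a time $e^{o(n)}$ and left in an exponentially long time. From now on $H=n^4L$.

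**Lemma 6.2.** *For every bounded Jordan measurable $G\subset\mathbb R^{d+1}$,*
$$\mathbf P\{\mathcal G\cap\tau G=\emptyset\}\to e^{-|G|}.$$
*On the torus of Theorem 6.1, a time interval of length $(1+o(1))H$ contains a germ with probability $(1+o(1))J_\gamma\ell^dH$.*

*Proof.* Place translates of $Q$ on a grid of period $(n+1)\Delta$. They contain germs independently, each with probability $p$. In each period cell, the remaining corridor is covered by a bounded number of slabs with one side $\Delta$ and the other sides $n\Delta$.

The cube $Q$ contains $\lfloor n/2\rfloor$ independent translates of such a slab. Since $p\to0$, a slab contains a germ with probability at most $Cp/n$. The corridors are therefore negligible. So are the incomplete cells, because all dimensions of the regions considered are much larger than $n\Delta$. Both claims follow, using $J_\gamma\ell^dH\to0$ for the second. ∎

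Consider $\eta=\eta^{[0]}$. Call $(i,s)\in\mathbb Z^d\times\mathbb N_0$ *regular* if two conditions hold:

* the conclusion of Theorem 5.1 holds for the ball $B(i,nL)$, with time origin $s$;
* no chain in $[s-L,s+L]$ ending in this ball covers a distance $n^2L/4$.

Given the past up to time $s-L$, regularity fails with probability at most $2e^{-n^2}$.

**Lemma 6.3.** *Let $(x,t)$ be a seed of $\eta^{[0]}$, let $i$ be an integer point nearest to $x$, and let $s=\max(\lceil t-L\rceil,0)$. If $(i,s)$ is regular, then either $(x,t)$ is a germ, or there is a seed $(x',t')$ with*
$$|x-x'|\le2n^2L,\qquad L/3\le t-t'\le L.$$

*Proof.* If $s>0$, alternative (a) provides $(x',t')$. If $s=0$, or if (b) holds, then $\eta_t=\eta_t^{[s]}\le\eta_t^{[t-L]}$ near $x$. By the condition on chains, the marks outside $B(x,n^2L)$ do not affect $\eta^{[t-L]}_t$ near $x$. So $(x,t)$ is a germ. ∎

*Proof of Theorem 6.1.* Put $u_k=\mathbf P_\emptyset\{\mathcal T>kH\}$ and $u_{-1}=1$. By Lemma 6.3, the first seed is a germ unless an irregular pair occurs. Germs after time $kH$ are independent of the past up to time $(k-1)H$. Lemma 6.2 and (6.1) thus give
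$$u_k-u_{k+1}\le q\,u_{k-1},\qquad q=(1+o(1))J_\gamma\ell^dH\le e^{-cn}.$$
By induction, $u_{k+1}\ge(1-\frac q{1-2q})u_k\ge(1-2q)u_k$. Conversely, a germ in $[kH+L,(k+1)H]$ is a seed and is independent of the past up to time $kH$. Hence, uniformly in $k$,
$$u_{k+1}/u_k=1-(1+o(1))J_\gamma\ell^dH.$$
This proves the first two assertions.

Let $\pi$ be either $\Pi^{qsd}$ or $\mathbf P_\emptyset\{\eta_{t-L}\in\cdot\mid\mathcal T>t-L\}$. In both cases $\mathbf P_\pi\{\mathcal T\le L\}\le4q$. Theorem 5.1, with a ball covering the torus, gives
$$\big\|\mathbf P_\pi\{\eta_L\in\cdot\mid\mathcal T>L\}-\mathbf P_\emptyset\{\eta_L\in\cdot\}\big\|\le8q+e^{-n^2}.\tag{6.2}$$
The last assertion follows by the triangle inequality. ∎

## 7 Estimates on $J_\gamma$ and the free energy barrier

This section concerns the Kac gas. Let
$$s(\rho)=\rho\log\rho+(1-\rho)\log(1-\rho),\qquad\Phi(\rho)=s(\rho)-\tfrac\beta2\rho^2-\rho\log z.$$
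Then $\Phi'(\rho)=\beta(F^{-1}(\rho)-\rho)$, so $\Phi$ has local minima at $\rho_\pm$, and (H3) reads $\Phi(\rho_+)<\Phi(\rho_-)$. For $g\in L^2(\mathbb R^d)$ with $0\le b+g\le1$, set
$$\mathcal F_b(g)=\int\big[\Phi(b+g)-\Phi(b)-\Phi'(b)g\big]+\frac\beta4\iint K(x-y)\big(g(x)-g(y)\big)^2.$$
The excess free energy over the vapour is $\mathcal F=\mathcal F_{\rho_-}$. It is continuous in $L^2$. The *barrier* is
$$\Gamma=\inf\ \sup_{t\ge0}\mathcal F(g_t),$$
where the infimum is over $L^2$-continuous paths with $g_0=0$ and $\mathcal F(g_t)\to-\infty$. Growing balls of density $\rho_+$ show that $\Gamma<\infty$.

Replacing $g$ by the symmetric decreasing rearrangement of $g_+$ is a contraction in $L^2$. By Riesz's inequality it does not increase $\mathcal F$, nor $\mathcal F_b$ when $g\geq0$ [20, Ch. 3].

We choose the level $\theta$ and two auxiliary levels so that $\rho_0<\theta_1<\theta<\theta_2<\rho_+$ and $\Phi(\theta_2)>\Phi(\rho_-)$, and we take $R_0$ large. We shall see in Sec. 8 that these choices do not affect $J_\gamma$ asymptotically.

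**Theorem 7.1.** *For the Kac gas, $\gamma^d\log J_\gamma\to-\Gamma$.*

The upper bound uses a restricted ensemble, as in [24, 25]. The lower bound uses a flow, as in [5]. Let $R_*-1$ be a radius given by Lemma 3.1 for the level $\theta_1$.

**Lemma 7.2.** *Let $\varepsilon>0$, and let $b>\rho_-$ be close enough to $\rho_-$. Consider an $L^2$-continuous path with $0\le g_t\le1-b$, going from $0$ to a function $g$ with $|\{g\ge\theta_1-\rho_-\}|\ge|B(0,R_*)|$. Then $\max_t\mathcal F_b(g_t)\ge\Gamma-\varepsilon$.*

*Proof.* We may assume $\max\mathcal F_b\le\Gamma$. Rearrange the path, and stop it when $g_t\ge\theta_1-\rho_-$ first holds a.e. on $B(0,R_*)$. Since $\Phi'''$ is bounded below on $[\rho_-,1)$,
$$\mathcal F(g)\le\mathcal F_b(g)+C(b-\rho_-)\|g\|_2^2.$$
Along the stopped path, $g_t\le\theta_1-\rho_-$ outside $B(0,R_*)$. Hence $\mathcal F(g_t)\ge c\|g_t\|_2^2-C$. For $b$ near $\rho_-$, these two inequalities bound $\|g_t\|_2$ uniformly, and so $\mathcal F(g_t)\le\mathcal F_b(g_t)+\varepsilon$.

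Continue the path by solving $\partial_t\rho=-\rho+F(K*\rho)$ for $\rho=\rho_-+g$. Along this flow,
$$\frac d{dt}\mathcal F=-\beta\int\big(F^{-1}(\rho)-K*\rho\big)\big(\rho-F(K*\rho)\big)\le-c\|\partial_t\rho\|_2^2.$$
If $\mathcal F$ stayed bounded below, we would have $\|g_t\|_2=o(\sqrt t)$. But $K*\rho$ solves (3.1), so Lemma 3.1 gives $\|g_t\|_2^2\ge ct^d$. Thus $\mathcal F$ decreases to $-\infty$, and the continued path is admissible in the definition of $\Gamma$. ∎

*Proof of Theorem 7.1.* Fix a small $a>0$. Cut space into cubic blocks of side $\gamma\lfloor a/\gamma\rfloor$, each with $N\sim a^dn$ sites. Let $\rho^\eta$ be the step function of block densities. If $\xi\le\eta$ and $\rho^\eta=\rho^\xi+g$, then (2.1) gives
$$\frac1n\log\frac{\mu(\eta)}{\mu(\xi)}=\int g\Big(\log z+\beta K*\rho^\xi+\frac\beta2K*g\Big)+O(a)\int g.\tag{7.1}$$
We also use
$$\frac{\binom{N-k}i}{\binom{k+i}i}=\frac{\binom N{k+i}}{\binom Nk},\qquad\frac{e^{-Ns(k/N)}}{N+1}\le\binom Nk\le e^{-Ns(k/N)}.\tag{7.2}$$

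*Upper bound.* Let $Q$ occupy the time interval $[L,L+n\Delta]$. Let $\Lambda$ be a box of $e^{o(n)}$ blocks, with empty exterior, containing the $n^2L$-neighbourhood of the spatial projection of $Q$. Take $b$ as in Lemma 7.2, rounded to a multiple of $1/N$. Put
$$g^\eta=(\rho^\eta-b)\mathbf 1\{\rho^\eta>b+a\},\qquad\mathcal R=\{\eta:g^\eta=0\}.$$

Suppose $g^\eta=g$ is supported on exactly $k$ blocks. Removing particles until these blocks have density $b$ gives some $\xi\in\mathcal R$, with $\rho^\xi\le b+a$ everywhere. Counting the pairs $(\eta,\xi)$ and using (7.1) and (7.2), we find
$$\mu\{g^\eta=g\}\le\mu(\mathcal R)\,(N+1)^k\exp\Big(-n\mathcal F_b(g)-n\big(\Phi'(b)-Ca\big)\int g\Big).$$
Here $\Phi'(b)>0$, and we choose $a$ with $Ca\le\Phi'(b)/2$. We have $n\int g\ge aNk$, while there are only $e^{o(n)k}$ possible functions $g$. Summing, for any $E>0$,
$$\mu\{\mathcal F_b(g^\eta)\ge E\}\le\mu(\mathcal R)e^{-nE}.$$

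Run the process in $\Lambda$ from $\mu(\cdot\mid\mathcal R)$. A germ in $Q$ is a seed of this process. A seed forces $\rho^\eta\ge(\theta+\theta_1)/2$ on a set of volume at least $cR_0^d$. For $R_0$ large and $b$ near $\rho_-$, the function $g^\eta$ then satisfies the end condition of Lemma 7.2.

Interpolate $g^{\eta_t}$ linearly between jumps. A jump concerns one block, so $\mathcal F_b$ varies by at most $Ca^d\le\varepsilon$ along each segment. The process must therefore visit $\{\mathcal F_b(g^\eta)\ge\Gamma-2\varepsilon\}$. Each update preserves $\mu$, so the law after any update is at most $\mu/\mu(\mathcal R)$. The expected number of updates is $e^{o(n)}$. Hence
$$J_\gamma\le p\le e^{-n(\Gamma-2\varepsilon)+o(n)}.$$

*Lower bound.* We work on $\mathbb T_\ell$ with $\ell=\lceil e^{\varepsilon n}\rceil$. Take a rearranged, nearly optimal path for $\Gamma$. Since $\mathcal F\to-\infty$, the volume of $\{\rho_-+g_t>\theta_2\}$ diverges. Stop the path at a time when this set contains $B(0,R_0+2)$.

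Multiply the path by a constant slightly below one, truncate it to a large ball $B'$, and then average it over blocks with $a$ small. By compactness of the path, these operations change $\mathcal F$ uniformly little. After polygonal approximation and rounding, we obtain step functions $g_0=0,g_1,\dots,g_m$, with $m=O(n)$ and $\mathcal F(g_j)\le\Gamma+\varepsilon$. The functions $Ng_j$ are integer-valued, and consecutive ones differ by one unit in one block.

Let $\mathcal A$ be the set of configurations whose block densities are within $a$ of $\rho_-$ on the $2$-neighbourhood of $B'$. Given $\xi\in\mathcal A$, order the empty sites of each block uniformly at random. Obtain $\xi_j$ by filling the first $Ng_j$ of them. For $a$ small this is possible, and $\xi_m$ has a seed. By (7.1), (7.2) and the uniform continuity of $s$, for $a$ small and every $\eta$,
$$\sum_{\xi\in\mathcal A}\mu(\xi)\,\mathbf P\{\xi_j=\eta\}\le e^{n(\Gamma+2\varepsilon)}\mu(\eta).$$
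Let $f$ vanish on configurations with a seed, and let $\mathcal E$ be the Dirichlet form. The jump rates are bounded below, so the Cauchy–Schwarz inequality along the paths $(\xi_j)$ gives
$$\mu(f^2\mathbf 1_{\mathcal A})\le Cm^2e^{n(\Gamma+2\varepsilon)}\mathcal E(f).$$

Take for $f$ the principal eigenfunction of the killed chain, with $\max f=1$. Then $\Pi^{qsd}=f\mu/\mu(f)$ and $\mathcal E(f)=\lambda\mu(f^2)\le\lambda\mu(f)$. Therefore
$$\Pi^{qsd}(f\mathbf 1_{\mathcal A})\le Cm^2e^{n(\Gamma+2\varepsilon)}\lambda.$$

The left side tends to one, for two reasons. First, $f$ is decreasing by monotonicity, so $f(\emptyset)=1$ and $\mathbf E_\emptyset[f(\eta_L);\mathcal T>L]=e^{-\lambda L}\to1$. Second, by (3.3), all but an arbitrarily small fraction of the sites near $B'$ were last updated before time $L$ with a threshold close to $F(\rho_-)=\rho_-$. The law of large numbers for the marks gives $\mathbf P_\emptyset\{\eta_L\in\mathcal A\}\to1$. Both facts transfer to $\Pi^{qsd}$ by (6.2).

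Theorem 6.1 now yields $J_\gamma\ge e^{-n(\Gamma+(d+3)\varepsilon)}$. ∎

## 8 Decay of the metastable state in infinite volume

We return to a general $F$. Let $\mathcal P$ be a Poisson process of unit intensity on $\mathbb R^d\times[0,\infty)$. The region transformed in the KJMA model is
$$\Xi=\bigcup_{(y,s)\in\mathcal P}\{(x,t):|x-y|\le c_*(t-s)\}.$$

**Theorem 8.1.** *Assume (H1)–(H3), and start the process on $\gamma\mathbb Z^d$ from the empty configuration. Let $\tau=J_\gamma^{-1/(d+1)}$. As $\gamma\to0$,*
$$\big(v_{\tau t}(\tau x)\big)_{x\in\mathbb R^d,\,t>0}\ \longrightarrow\ \big(\rho_-+(\rho_+-\rho_-)\mathbf 1_\Xi(x,t)\big)_{x\in\mathbb R^d,\,t>0}$$
*in the sense of finite-dimensional distributions. In particular, (1.2) holds for every $t>0$. For the Kac gas, $\gamma^d\log\tau\to\Gamma/(d+1)$.*

Over times of order $\tau$, the law of large numbers fails at many places. We first record that these failures are sparse.

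Fix a small $\delta>0$. Choose an integer $T$ large, and then $a$ small. Call the cell $(i+[0,1)^d)\times[kT,(k+1)T]$ *defective* if the event of Lemma 3.2, with centre $i$ and initial configuration $\eta_{kT}$, fails. By Lemma 3.1 and (3.2), if the cell of $x$ at step $k$ is not defective, the following rules hold.

* **(R1)** If $(x,kT)$ is a seed, then every point of $B(x,(c_*-\delta)T)$ is a seed at time $(k+1)T$.
* **(R2)** If $(x,(k+1)T)$ is high, then some point of $B(x,(c_*+\delta)T)$ is high at time $kT$.
* **(R3)** If $(x,t)$ is a seed in this cell, then some point within distance $C(T)$ of $x$ is high at time $kT$.

Given the past, the defects of one step have a finite range of dependence. So any $m$ given cells are all defective with probability at most $e^{-c_2nm}$. Put $W=n^3H=e^{o(n)}$. By (6.1) and a union bound, there is a constant $m$ such that, with probability tending to one, uniformly in the initial configuration,
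$$\text{every cube of side }n^3W\text{ within distance }\tau^2\text{ of the origin meets fewer than }m\text{ defective cells.}\tag{8.1}$$

**Lemma 8.2.** *Suppose that $(0,0)$ is a seed, that $\delta\tau\le t\le\tau/\delta$, and that $|x|\le(c_*-3\delta)t$. Then $v_t(x)\to\rho_+$ in probability, uniformly in $x$, $t$ and the initial configuration.*

*Proof.* Let $k_*=\lfloor t/T\rfloor-k_0$, with $k_0$ a large constant. Consider the $m$ parallel lines
$$k\mapsto kx/k_*+j\mathbf e_1,\qquad0\le j<m,$$
where $\mathbf e_1$ is the first coordinate vector. They occupy distinct cells at each step and advance by at most $(c_*-2\delta)T$ per step. By (R1), a seed travels along a line as long as that line meets no defect. In a bounded number $k_1$ of steps without defects near the lines, a seed on one line produces seeds on all of them.

With probability tending to one, (8.1) holds and there is no defect within distance $n$ of the lines during the first $n$ and the last $n$ steps. All lines then carry seeds at step $n$.

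Suppose they all carry seeds at a step $k\le k_*-n$. By (8.1), one line meets no defect during $[k,k+n]$. Also, $[k+n/2,k+n]$ contains $k_1$ consecutive steps with no defect within distance $n$ of the lines. So all lines carry seeds again at some step in $[k+n/2,k+n]$. By induction this happens at some step in $[k_*-n,k_*]$, and hence $(x,k_*T)$ is a seed.

Finally, apply Lemmas 3.1 and 3.2 on the remaining time interval, together with $S_t2\to\rho_+$, and let $k_0\to\infty$. ∎

**Lemma 8.3.** *With probability tending to one, for every seed $(x,t)$ of $\eta^{[0]}$ with $|x|,t\le\tau/\delta$, there is a germ $(y,s)$ with $0\le s\le t$ and*
$$|x-y|\le(c_*+3\delta)(t-s)+W.$$

*Proof.* We may assume (8.1), and that all pairs within distance $\tau^2$ of the origin are regular. We move backwards from seed to seed until we reach a germ. Let $(x,t)$ be the current seed, and suppose it is not a germ.

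*Long move.* Suppose that $t\ge2H$ and that no defective cell meets $B(x,nH)\times[t-2H,t]$. By (R3) and (R2), there is a backward sequence of high points, one at each multiple of $T$, moving at speed at most $c_*+\delta$ down to time $t-H-2L$.

Let $s=\lfloor t-H-L\rfloor$, and let $i$ be an integer point nearest to this sequence at time $s$. The ball $B(i,nL)$ contains a high point at every multiple of $T$ in $[s,s+L/2]$. So alternative (b) of Theorem 5.1 fails, and (a) provides a seed $(x',t')$. Since $n^2L=o(H)$,
$$H\le t-t'\le2H,\qquad|x-x'|\le(c_*+2\delta)(t-t').$$

*Short move.* In all other cases, move to the seed given by Lemma 6.3. This move has speed at most $6n^2$.

Each move lowers the time by at least $L/3$, so the procedure ends at a germ $(y,s)$. Divide time into periods of length $W$. The moves that start in one period, together with the regions inspected for defects, lie in a cube of side $n^3W$. A short move starts either before time $2H$, or at most $2H+T$ after the beginning of one of the fewer than $m$ defective cells meeting this cube.

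The short moves of one period therefore last at most $4mH$ in total. They cover a distance at most $24mn^2H\le\delta W$. Summing over at most $(t-s)/W+2$ periods, where $t$ is the time of the original seed, gives the claim. ∎

*Proof of Theorem 8.1.* Fix $(x,t)$ with $t>0$, and let $\delta$ be small. Define
$$\begin{aligned}
G&=\{(y,s):\ 0\le s\le t,\ |y-x|\le c_*(t-s)\},\\
G^-&=\{(y,s):\ \delta\le s\le t-\delta,\ |y-x|\le(c_*-3\delta)(t-s)\},\\
G^+&=\{(y,s):\ 0\le s\le t,\ |y-x|\le(c_*+3\delta)(t-s)+\delta\}.
\end{aligned}$$

If $\tau G^-$ contains a germ, it contains a seed. Apply the strong Markov property at the first such seed, and then Lemma 8.2. On this event, $v_{\tau t}(\tau x)-\rho_+\to0$ in probability.

Suppose instead that $\tau G^+$ contains no germ. By Lemma 8.3 and $W=o(\tau)$, there is no seed in $B(\tau x,2n^2L)\times[\tau t-L,\tau t]$, up to probability $o(1)$. By Theorem 5.1, the process then agrees near $(\tau x,\tau t)$ with the process started empty at time $\lceil\tau t-L\rceil$. On this event, (3.3) gives $v_{\tau t}(\tau x)-\rho_-\to0$ in probability.

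By Lemma 6.2, the remaining case has asymptotic probability at most $|G^+\setminus G^-|$, which tends to zero with $\delta$. Therefore
$$v_{\tau t}(\tau x)-\rho_--(\rho_+-\rho_-)\mathbf 1\{\mathcal G\cap\tau G\ne\emptyset\}\to0\quad\text{in probability}.$$
Lemma 6.2, applied to finite unions of such cones, shows that the joint law of these indicators converges to that of the variables $\mathbf 1\{\mathcal P\cap G\ne\emptyset\}=\mathbf 1_\Xi(x,t)$.

By translation invariance, $\mathbf E[v_{\tau t}(0)]=(1+O(\gamma))\,\mathbf E[\eta_{\tau t}(0)]$. Since $|G|=\omega_dc_*^dt^{d+1}/(d+1)$, we obtain (1.2).

The mean density is nondecreasing in time, and the limit in (1.2) is strictly increasing. So (1.2) determines $J_\gamma$ up to a factor $1+o(1)$, whatever the choice of $\theta$, $R_0$ and $L$. The last assertion therefore follows from Theorem 7.1. ∎
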